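\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\hh}{\mathsf h}
\newcommand{\ii}{\mathsf i}
\newcommand{\pp}{\mathsf p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Gl}{\operatorname{Gl}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

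\title{Gluing $\Z_2$-Harmonic 1-forms to Flat $\SL$ Connections on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taubes proved that divergent sequences of flat $\SL$ connections on a closed 3-manifold subconverge, after rescaling, to $\Z_2$-harmonic 1-forms. We prove a converse for every such form $\nu$ that is non-degenerate along a smooth singular set and has Morse zeros elsewhere. The flat connections near $\nu$ correspond bijectively to the critical points of a holomorphic function $W$ on an open subset of a vector bundle over a Prym torus. Thus $\nu$ is a limit of flat connections exactly when $W$ has critical points going to infinity in the direction of $[\nu]$.

We compute the leading term of $W$ by counting the shortest flow lines of $\nu$ that join its zero set to itself. If there are no such flow lines, gluing is unobstructed. A single shortest one with an end on the singular set prevents $\nu$ from being a limit. Both cases occur.
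\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

$\Z_2$-harmonic 1-forms describe how flat $\SL$ connections on a closed 3-manifold escape to infinity. This is the content of Taubes's compactness theorem \cite{Taubes, WZ}. To understand the ends of the character variety one also needs a gluing theorem, which says which forms occur as limits and describes the connections near each one.

In two related settings the gluing is unobstructed. On a Riemann surface, every quadratic differential with simple zeros is a limit, and the nearby solutions are parameterized by a Prym variety \cite{MSWW, Mochizuki}. For the two-spinor Seiberg--Witten equations in dimension three, Parker glued generic $\Z_2$-harmonic spinors to solutions \cite{Parker}. Guided by the latter result, He and Parker conjectured that a 3-manifold with zero-dimensional character variety carries no singular $\Z_2$-harmonic 1-forms \cite[Conj.~1.14]{HP}. This was disproved by He--Wentworth--Zhang \cite{HWZ}, and Chen--He then found non-degenerate examples even on $S^3$ \cite{CH}. So gluing to flat connections must be obstructed. One necessary condition is known: a limit comes from a harmonic map to an $\R$-tree \cite{HWZ}. That condition is not sufficient.

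In this article we identify the full obstruction and prove the corresponding gluing theorem.

\subsection{$\Z_2$-Harmonic 1-forms and Flat Connections}
Let $(Y,g)$ be a closed, connected, oriented Riemannian 3-manifold. A $\Z_2$-harmonic 1-form is a triple $(\cZ,\ell,\nu)$, where $\ell$ is a flat Euclidean line bundle on $Y-\cZ$ and $\nu$ is a closed and coclosed $\ell$-valued 1-form with $\nabla\nu\in L^2$.

\begin{defn}
The form $(\cZ,\ell,\nu)$ is {\bf Morse} if
\begin{enumerate}
\item[(i)] $\cZ$ is a non-empty smooth link and $\ell$ has holonomy $-1$ around each meridian;
\item[(ii)] $|\nu|\geq c\cdot\mathrm{dist}(-,\cZ)^{1/2}$ near $\cZ$;
\item[(iii)] the zeros of $\nu$ in $Y-\cZ$ are non-degenerate.
\end{enumerate}
We write $P$ for the finite set of these zeros, $S=\cZ\cup P$, and $k=\dim H^1(Y-\cZ;\ell)$.
\end{defn}

The smooth, non-degenerate forms of \cite{HP} with $\cZ\ne\emptyset$ are those with $P=\emptyset$. The examples of \cite[Thm.~1.5]{CH}, which exist on every $Y$ for a suitable metric, are also Morse. The number $k$ is the anti-invariant first Betti number of the double branched cover, and $[\nu]\neq0$ by Hodge theory.

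Let $\cR(Y)$ be the $\SL$ character variety. Each of its points is represented by a completely reducible representation $\rho$. There is a $\rho$-equivariant harmonic map $f:\widetilde Y\to\HH$, equivalently a harmonic metric on the flat bundle \cite{Corlette}. If the flat connection is written $A+i\varphi$ using this metric, then $f^*g_{\HH}$ is a constant multiple of $\tr(\varphi\otimes\varphi)$. A sequence $\rho_n$ {\bf converges to $\nu$} in Taubes's sense if, for some $t_n\to\infty$,
\begin{equation}\label{taubes}
(2t_n)^{-2}f_n^*g_{\HH}\longrightarrow\nu\otimes\nu .
\end{equation}
By the compactness theorem it suffices that this hold weakly. We call $\nu$ a {\bf limit} if such a sequence exists.

\begin{defn}
A {\bf limiting configuration} is a flat $\SL$ bundle $V\to Y-\cZ$ with a parallel section $\sigma$ of $\ell\otimes\mathfrak{sl}(V)$ such that $\sigma^2=1$. Locally $V=L_+\oplus L_-$ splits into the eigenlines of $\sigma$. The set of isomorphism classes is denoted $\cT$.
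\end{defn}

The set $\cT$ is either empty or a torsor for $H^1(Y-\cZ;\C^*_\ell)$, where $\ell$ acts on $\C^*$ by inversion. It has finitely many components. Each is a torus $H^1(Y-\cZ;\ell\otimes\C)/2\pi i\Lambda$, where $\Lambda$ is the lattice of integral classes, and we take a unitary configuration as its origin. Let $\zeta=(\zeta_1,\dots,\zeta_k)$ be coordinates for a real basis whose first vector is $[\nu]$, and put $t=\Re\zeta_1$.

At each $p\in P$, choose the sign of $\nu$ for which $p$ has index 1. The lines $\mathrm{Hom}(L_-,L_+)_p$ form a holomorphic vector bundle $E\to\cT$ of rank $|P|$. It has fiber coordinates $y=(y_p)$, normalized in Section \ref{models}. The parameter space for gluing is
$$U(\eta)=\big\{(\zeta,y)\in E\ \big|\ t>1/\eta,\quad |\Re\zeta_j|<\eta t\ \text{ for } j\geq2,\quad |y|<e^{\eta t}\big\}.$$

\subsection{Main Results}
Our first theorem describes all flat connections near $\nu$.

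\begin{thm}\label{maina}
Let $(\cZ,\ell,\nu)$ be a Morse $\Z_2$-harmonic 1-form. For sufficiently small $\eta>0$ there are a holomorphic function $W:U(\eta)\to\C$ and a holomorphic map $\Gl:\Crit(W)\to\cR(Y)$ with the following properties.
\begin{enumerate}
\item[(i)] $\Gl$ is a homeomorphism onto an open set of irreducible characters.
\item[(ii)] A sequence in $\cR(Y)$ converges to $\nu$ if and only if, for every $\eta'\in(0,\eta]$, all but finitely many of its terms lie in $\Gl(\Crit(W)\cap U(\eta'))$.
\end{enumerate}
In particular, $\nu$ is a limit if and only if $W$ has a critical point in every $U(\eta')$.
\end{thm}

The function $W$ is the Chern--Simons functional restricted to a finite-dimensional family of connections. To compute it we use the dynamics of $\nu$. There are coordinates in which $\nu=\pm d\Re z^{3/2}$ near $\cZ$ and $\nu=d(x_1^2+x_2^2-x_3^2)$ near $P$ (Lemma \ref{standard}). Fix an $\ell$-valued vector field $X$ with $\nu(X)>0$ on $Y-S$, which near $S$ is a positive multiple of the Euclidean gradient in these coordinates.

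\begin{defn}
A {\bf separatrix} is a trajectory of $\pm X$ that either leaves $\cZ$ or leaves a point of $P$ within the plane $x_3=0$. Its {\bf length} is the integral of $|\nu|$ along it. Let $L_0\in(0,\infty]$ be the infimum of the lengths of separatrices that end on $S$.

A {\bf link} of $X$ is a trajectory that is a separatrix at both ends. It is {\bf transverse} if the two surfaces swept out by the nearby separatrices meet transversely along it. We call $X$ {\bf regular} if $L_0<\infty$ and every separatrix of length $L_0$ ending on $S$ is a transverse link.
\end{defn}

\begin{thm}\label{mainb}
The function $W$ of Theorem \ref{maina} can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] If $L_0=\infty$, then $W\equiv0$.
\item[(ii)] If $X$ is regular, it has finitely many links $\gamma$ of length $L_0$, and for some $c>0$
$$W(\zeta,y)=\sum_\gamma c_\gamma\,y_\gamma\,e^{-2\langle\gamma,\zeta\rangle}+O\big(e^{-(2L_0+c)t}\big).$$
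Here $c_\gamma$ is a constant of modulus one on each component of $\cT$, $y_\gamma$ is the product of the $y_p$ over the ends of $\gamma$ in $P$, and $\langle\gamma,\cdot\rangle$ is a real linear functional with $\langle\gamma,[\nu]\rangle=L_0$.
\end{enumerate}
\end{thm}

\begin{rem}
Several ideas used here come from elsewhere. The regluing by unipotent matrices along walls is the nonabelianization of Gaiotto--Moore--Neitzke \cite{GMN}; three-dimensional versions appear in \cite{DvdV, FN, ELPS} and a sheaf-theoretic one in \cite{Kuwagaki}. Lagrangian Floer theory \cite{FOOO}, applied to the graph of $\pm\nu$ in $T^*Y$, suggests an obstruction given by a potential that counts discs or flow lines. Our linear theory is a version of Witten's deformation \cite{Witten}, with homotopies built from flows as in \cite{HL}. What is new is a convergent obstruction theory for actual flat connections on closed 3-manifolds, together with the proof that it accounts for every sequence converging to $\nu$. The papers \cite{HP, HWZ} mention forthcoming work of Parker on gluing for these equations, which we have not seen. We make no claim about forms that are not Morse.
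\end{rem}

\subsection{Examples and Applications}
Theorems \ref{maina} and \ref{mainb} give criteria in both directions.

\begin{cor}\label{criteria}
Let $\nu$ be Morse.
\begin{enumerate}
\item[(a)] If $\cT\neq\emptyset$ and $L_0=\infty$ for some $X$, then $\nu$ is a limit, and the corresponding end of $\cR(Y)$ is parameterized by the complex manifold $U(\eta)$ of dimension $k+|P|$.
\item[(b)] If some regular $X$ has exactly one link of length $L_0$, and this link has an end on $\cZ$, then $\nu$ is not a limit.
\end{enumerate}
\end{cor}

He and Parker predicted that $\dim_\R\cR(Y)=2k$ along the top boundary stratum \cite[Sec.~4.4]{HP}. The next result confirms this when $P=\emptyset$ and the class $[\nu]$ is generic.

\begin{cor}\label{dichotomy}
Suppose that $\nu$ is Morse, that $P=\emptyset$, and that $[\nu]$ pairs non-trivially with every non-zero element of the lattice dual to $\Lambda$ (as always happens when $k=1$). Then $\nu$ is a limit if and only if $W$ vanishes identically over some component of $\cT$. In that case $\nu$ is a limit of points on a component of $\cR(Y)$ of complex dimension exactly $k$.
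\end{cor}

In general, Theorem \ref{maina} bounds the dimension of $\cR(Y)$ near $\nu$ by $k+|P|$. For connected sums, \cite[Sec.~4.4]{HP} observes that $k$ falls short of the expected dimension by two. Our bound shows that a Morse form with this value of $k$ can be a limit of points on a component of the expected dimension only if it has at least two ordinary zeros.

\begin{cor}\label{examples}
\begin{enumerate}
\item[(a)] Let $q$ be a quadratic differential with simple zeros on a closed surface $\Sigma$ of genus at least two. If no gradient line of $\Re\sqrt q$ joins two zeros, then $\nu=\Re\sqrt q$ on $S^1\times\Sigma$ satisfies Corollary \ref{criteria}(a).
\item[(b)] The mapping torus of a non-separating Dehn twist in genus two carries, for a suitable metric, a Morse form with $P=\emptyset$ that comes from a harmonic map to a tree but is not a limit.
\item[(c)] If $Y$ is a $\Z_2$-homology sphere and $\cR(Y)$ is finite, then $L_0<\infty$ for every Morse form and every $X$.
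\end{enumerate}
\end{cor}

Part (c) is what remains true of \cite[Conj.~1.14]{HP} on such manifolds: the forms may exist, but they must have flow lines returning to the zero set.

The proofs need no Nash--Moser theory, because we solve only the flatness equation. That equation does not involve the metric, so $\cZ$ never has to move. Harmonic metrics enter afterwards, through the coarse geometry of $\HH$. Section \ref{linear} constructs model connections and inverts their linearization. Section \ref{gluing} proves Theorem \ref{maina}, and Section \ref{applications} proves Theorem \ref{mainb} and the corollaries.

\section{Model Connections and Linear Theory}\label{linear}

\subsection{Standard Coordinates}

\begin{lm}\label{standard}
After multiplying $\nu$ by a large constant and applying a $C^1$ isotopy that is smooth away from $\cZ$, the following hold.
\begin{enumerate}
\item[(i)] Each component of $\cZ$ has a neighborhood $(\{|z|<10\}\times\R)/(z,s+1)\sim(\omega z,s)$, with $\omega^3=1$, on which $\nu=\pm du$ for $u=\Re z^{3/2}$.
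\item[(ii)] Each $p\in P$ has a neighborhood $\{|x'|<10,\ |x_3|<10\}$, with $x'=(x_1,x_2)$, on which $\nu=du$ for $u=|x'|^2-x_3^2$.
\end{enumerate}
\end{lm}

\begin{proof}
Near $\cZ$ we have $\nu=d(\Re(B(s)z^{3/2})+E)$, with $B$ nowhere zero and $\nabla^jE=O(|z|^{5/2-j})$ for $j\le2$; see \cite{Donaldson} and \cite[Sec.~2.1]{HP}. Absorb $B$ into $z$, which is then determined up to a cube root of unity. Multiply $E$ by a cut-off supported close to $\cZ$ and set $\nu_\tau=\nu-\tau\,dE$. The vector field $E\nu_\tau^\sharp/|\nu_\tau|^2$ is single-valued and $O(|z|^2)$, with derivative $O(|z|)$. By Moser's argument its flow carries $\nu$ to $\nu_1$. Part (ii) is the Morse lemma, since harmonic functions have no local extrema.
\end{proof}

We use the smooth structure of these coordinates. The metric $g$ will be needed only for Lipschitz bounds and subharmonicity, which the isotopy does not affect.

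Let $N_r$ be the union of the tubes $|z|<r$, let $B_r$ be the union of the boxes of size $r$, and put $O_r=N_r\cup B_r$. The zero set of $u$ divides a normal disc into three {\bf sectors}, indexed by $j\in\Z_3$. On each sector we take $u>0$, and we call its central ray a {\bf wall}. The pair $(j,u)$ is a point of a metric tripod.

\subsection{The Model Connections}\label{models}
Fix $e_0,e_1,e_2\in\C^2$ with $e_0+e_1+e_2=0$ and $\det(e_j,e_{j+1})=1$. Let $V_N$ be a flat bundle on a tube, with fiber $\C^2$, whose holonomy is $\pm$ the cyclic permutation of the $e_j$ induced by $\omega$.

On sector $j$, let $\theta_j(\arg z)$ be a step function equal to $0$ near sector $j-1$ and to $1$ near sector $j+1$. We require $d\theta_j$ to be supported within angle $\pi/6$ of the wall, and the three functions to be rotations of each other. Put
$$L_+=\C e_j,\qquad L_-=\C f_j,\qquad f_j=e_{j-1}+\theta_je_j .$$
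The two lines are exchanged on passing to the next sector. Declaring the frames $(e_j,f_j)$ to be parallel and orthonormal therefore defines a unitary limiting configuration $d_\ab$ on the punctured tube. The flat connection of $V_N$ is
\begin{equation}\label{wall}
d_\ab+\textstyle\sum_jd\theta_j\,n_j,\qquad n_jf_j=e_j,\quad n_je_j=0 .
\end{equation}

Every limiting configuration on the punctured tube is isomorphic to this one for exactly one choice of sign in $V_N$, and the isomorphism is unique up to $\pm1$. Indeed, the meridian acts by an antidiagonal matrix, which is unique up to diagonal conjugation and commutes with no diagonal matrix of determinant one except $\pm1$.

Let $\chi$ be a cut-off equal to 1 on $O_8$ and supported in $O_9$. Put $w=\chi u$ and $\alpha_1=\nu-dw$. The punctured tubes have no $\ell$-twisted cohomology. So we may complete $\alpha_1$ to a basis $\alpha_1,\dots,\alpha_k$ of $H^1(Y-\cZ;\ell)$ consisting of closed forms vanishing on $O_8$, and choose a Poincar\'e dual basis of closed 2-forms $\alpha_j^\vee$ vanishing on $O_8$. The groups $H^0$ and $H^3$ vanish.

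Fix a component of $\cT$. Glue its origin to the bundles $V_N$ to get a bundle $V\to Y$. Let $\chi_0$ equal 1 on $N_7$ and be supported in $N_8$, and define
$$A_\ab(\zeta)=A_\ab(0)+\textstyle\sum_j\zeta_j\alpha_j\sigma,\qquad A_0(\zeta)=A_\ab(\zeta)+\chi_0\sum_jd\theta_j\,n_j .$$
By \eqref{wall}, $A_0(\zeta)$ extends smoothly over $\cZ$. Its curvature $F_0=d\chi_0\wedge\sum d\theta_j\,n_j$ does not depend on $\zeta$.

On each box fix a parallel orthonormal unimodular frame $(e_+,e_-)$ of $L_+\oplus L_-$. Let $n_+$ and $n_-$ be the upper and lower matrix units. The coordinate $y_p$ is the coefficient of $n_+$. Translation of $\zeta$ by $2\pi i\Lambda$ is realized by a unitary diagonal gauge transformation, which is $\pm1$ on each tube and constant on each box. All constructions below are equivariant under these transformations, so they descend to $E$.

\subsection{Weighted Norms}
Fix constants $0<\varepsilon\ll\delta\ll1$, and let $t$ be large and $|\Re\zeta_j|<2\delta t$ for $j\ge2$. The {\bf plain norm} on $V$ is obtained by multiplying the unitary norm on $L_\pm$ by $e^{\mp tw}$. In this norm, an $A_\ab(\zeta)$-parallel section $v_\pm$ of $L_\pm$ satisfies
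\begin{equation}\label{growth}
d\log|v_\pm|=\mp t\nu_\zeta,\qquad\nu_\zeta=\nu+\textstyle\sum_{j\ge2}t^{-1}(\Re\zeta_j)\alpha_j .
\end{equation}
The {\bf shifted norm} is defined in the same way, with $w+2\delta\chi$ in place of $w$ on the boxes. It satisfies \eqref{growth} with a form that equals $\nu$ on $O_8$ and is $\nu+O(\delta)$ everywhere. The purpose of the shift is to make $y_pn_+$ small. Unless stated otherwise we use the shifted norm and the induced operator norm.

Near $\cZ$, use the coordinates $\lambda_j(\xi)=\det(e_j,\xi e_j)$ on $\mathfrak{sl}(2,\C)$. Writing $\xi$ in the basis $(e_j,e_{j-1})$ shows that, on sector $j$ of $N_8$,
\begin{equation}\label{tripodnorm}
|\xi|\asymp e^{2tu}|\lambda_j|+|\lambda_{j+1}-\lambda_{j-1}|+e^{-2tu}|\lambda_{j-1}|
\end{equation}
with uniform constants.

Write $d$ for the exterior covariant derivative of $A_0(\zeta)$. Let $\Omega^m$ be the completion of the smooth $\mathfrak{sl}(V)$-valued $m$-forms in the norm
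$$\|\omega\|=\sup|\omega|+\sup|d\omega| .$$
The operator $d$ and the bracket are uniformly bounded. The spaces do not depend on $\zeta$, and the norms change by bounded factors when $\zeta$ moves a bounded distance. Connections in $A_0+\Omega^1$ are continuous, and the flat ones have holonomy representations as usual.

We call a quantity {\bf tame} if its norm is at most $Ce^{O(\varepsilon t)}$, and {\bf negligible} if its norm is at most $Ce^{-ct}$. The constant $c>0$ and the constants in $O(\cdot)$ are independent of $\delta$ and $\varepsilon$, while $C$ may depend on them. We write $a\lesssim b$ if $a\le Ce^{O(\varepsilon t)}b$, and $\approx$ for equality up to a negligible error. Since $\varepsilon\ll\delta\ll c$, tame factors and factors $e^{O(\delta t)}$ preserve negligibility.

We have $|n_j|=e^{-2tu}$. Hence $F_0\approx0$ and $d^2\approx0$, and $A_0\approx A_\ab$ outside $N_{1/2}$.

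\subsection{A Homotopy Operator}
Let $H^1$ and $H^2$ be copies of $\C^k\oplus\C^P$, normed by $|\dot\zeta|+e^{-4\delta t}|y|$ and $|\kappa'|+e^{4\delta t}|\kappa''|$ respectively. Let $H^0=H^3=0$. Let $\chi_1$ be a cut-off equal to 1 on $O_1$ and supported in $O_2$.

On each box choose a step function $\vartheta(x_3)$ from 0 to 1, with $d\vartheta$ supported in $x_3^2\leq\varepsilon$. Choose also a 2-form $\varpi(x')$ of integral one supported in $|x'|^2\le\varepsilon$. Define $\ii:H^m\to\Omega^m$ by
$$\ii(\dot\zeta,y)=\textstyle\sum\dot\zeta_j\alpha_j\sigma+\sum y_p\,\chi_1d\vartheta\,n_+,\qquad\ii(\kappa',\kappa'')=\sum\kappa'_j\alpha_j^\vee\sigma+\sum\kappa''_p\,\chi_1\varpi\,n_- .$$
Then $\ii$ is tame and $d\ii\approx0$. The pairing $\int\tr(\ii v\wedge\ii\kappa)$ between $H^1$ and $H^2$ is uniformly non-degenerate. We abbreviate $\ii(0,y)$ to $\ii y$, and write $\|y\|=e^{-4\delta t}|y|$.

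\begin{prop}\label{homotopy}
There are tame operators $\hh:\Omega^m\to\Omega^{m-1}$ and $\pp:\Omega^m\to H^m$, holomorphic in $\zeta$, such that
$$d\hh+\hh d\approx1-\ii\pp,\qquad\pp d\approx0,\qquad\pp\ii=1,\qquad\hh\ii=0 .$$
\end{prop}

\begin{proof}
Brackets with $d$ are graded commutators. It suffices to bound the operators, and the remainder $R=[d,\hh]-1+\ii\pp$, in the supremum norm. The derivative terms are then controlled by
$$d\hh=1-\ii\pp-\hh d+R,\qquad dR-Rd=d^2\hh-\hh d^2+(d\ii)\pp-\ii(\pp d).$$
We use repeatedly that a smooth homotopy from $F$ to $G$ gives an operator $I$, by integration along its paths, with $[d,I]=G^*-F^*$.

\smallskip\noindent\underline{Step 1: The tubes.} On $N_7$ the connection is flat. We construct a tame operator $\mathsf k$, from forms on $N_7$ to forms on $N_2$, with $[d,\mathsf k]\approx1$.

Choose a smooth map $Q$ from $N_2$ into the union of the walls that sends a point of sector $j$ to the point of wall $j$ with the same $s$ and with radius $q(z)$. Here $q$ vanishes near the edges of the sectors and $|q^{3/2}-u|\le\varepsilon$. Scaling $\operatorname{Im}z^{3/2}$ to zero in each sector is a continuous homotopy that preserves $(j,u)$. After smoothing, it follows that the inclusion is homotopic to $Q$ through maps that move $(j,u)$ by at most $2\varepsilon$. By \eqref{tripodnorm}, the corresponding operator is tame. It remains to contract $Q^*$.

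Let $\mathrm{pr}$ be the projection to $\cZ$, and let $b_j$ be the projection to the curve of radius 6 on wall $j$. Let $I$ and $I_j$ be the operators of the radial homotopies from $\mathrm{pr}$ to $Q$ and to $b_j$. Let $\xi_j$ be the basis dual to the $\lambda_j$. The operator $\mathsf k'=I-\sum_j\xi_j\lambda_jI_j$ is invariant under the holonomy of the tube, and
$$[d,\mathsf k']=Q^*-\textstyle\sum_j\xi_j\lambda_jb_j^* .$$
The sum is negligible on $N_2$, because $|\lambda_j(\omega)|\le Ce^{-2t\cdot6^{3/2}}\sup|\omega|$ along $b_j$.

To see that $\mathsf k'$ is tame, let $\sup|\omega|\le1$ and consider a point of sector $j$. Up to sign, $\lambda_j(\mathsf k'\omega)$ is the integral of $\lambda_j(\omega)$ along wall $j$ from radius $q$ to radius 6. It is therefore $\lesssim e^{-2tu}$. Each $\lambda_iI_i\omega$ is bounded. Hence \eqref{tripodnorm} gives $|(\lambda_{j+1}-\lambda_{j-1})\mathsf k'\omega|\lesssim1$ and $|\lambda_{j-1}\mathsf k'\omega|\lesssim e^{2tu}$. These are the three bounds that \eqref{tripodnorm} requires.

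\smallskip\noindent\underline{Step 2: The boxes.} Consider forms that are multiples of $n_\pm$. Write the coordinates as $(\xi,\xi')$, where $\xi=x_3$ for $n_+$ and $\xi=x'$ for $n_-$. Then
$$|n_\pm|=e^{\mp4\delta t}e^{2t(|\xi|^2-|\xi'|^2)} .$$
Consequently, pulling back by a map that increases $|\xi|$ and decreases $|\xi'|$ is tame.

Let $\chi_2(\xi)$ equal 1 for $|\xi|\le5$ and vanish for $|\xi|\geq6$. Apply to $\chi_2\omega$, extended by zero in $\xi$, the homotopy that scales $\xi'$ to zero and dilates $\xi$ by $6/\sqrt\varepsilon$. The result is a form in $\xi$ alone, supported in $|\xi|^2\le\varepsilon$. Now apply the compactly supported Poincar\'e lemma in that ball, at the cost of a factor $e^{2\varepsilon t}$. The term arising from $d\chi_2$ is negligible on $B_2$. We obtain a tame operator $\mathsf k$ with
$$[d,\mathsf k]\approx1-d\vartheta\,n_+\pp_P\qquad\text{or}\qquad[d,\mathsf k]\approx1-\varpi\,n_-\pp_P\qquad\text{on }B_2 .$$
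Here $\pp_P\omega$ is the integral over $\xi'=0$ of the coefficient of $\chi_2\omega$. It is bounded as a map to $H^*$, and $\pp_Pd\approx0$.

\smallskip\noindent\underline{Step 3: Clearing the zero set.} Define $T=1-\chi_1-d\chi_1\wedge\mathsf k$ on the tubes and on the off-diagonal parts over the boxes, and $T=1$ otherwise. Steps 1 and 2 give
$$[d,\chi_1\mathsf k]\approx1-T-\ii\pp_P,\qquad dT\approx Td .$$
The image of $T$ lies in the subcomplex $\Omega'$ of forms that vanish on $N_1$ and whose off-diagonal parts vanish on $B_1$.

\smallskip\noindent\underline{Step 4: The remaining region.} On forms vanishing on $N_{1/2}$ we have $d\approx d_\ab$, and $d_\ab$ preserves the splitting into diagonal and off-diagonal parts.

A diagonal form in $\Omega'$ is an anti-invariant form on the closed double branched cover. Hodge theory for a smooth invariant metric gives an operator $\hh_0$, bounded in the supremum norm, with $[d_\ab,\hh_0]=1-\ii\pp_D$. Here $\pp_D$ computes the cohomology class, and we have adjusted $\hh_0$ by an operator of finite rank in order to use the representatives $\alpha_j,\alpha_j^\vee$. The radial homotopy $\mathsf k_0$ contracts the anti-invariant forms on the tubes. Let $\chi_3$ equal 1 on $N_{1/2}$ and be supported in $N_1$. Then $1-\chi_3-d\chi_3\wedge\mathsf k_0$ is a chain map that fixes forms vanishing on $N_1$. Composing $\hh_0$ with it, we may assume that the image of $\hh_0$ vanishes on $N_{1/2}$.

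For the off-diagonal part, take an $\ell$-valued vector field $X_0$ that vanishes near $S$ and satisfies $\nu(X_0)\geq0$, with strict inequality outside $O_{1/3}$. Make it so slow that, in unit time, no trajectory joins $O_{1/2}$ to the complement of $O_1$. By \eqref{growth}, parallel transport along $\pm X_0$ contracts $\mathrm{Hom}(L_\mp,L_\pm)$. So pushing forward by the time-one flow of $\pm X_0$ is negligible on $\Omega'$. The corresponding homotopy operator is bounded and holomorphic in $\zeta$, and its image vanishes on $O_{1/2}$.

Together these operators give a tame $\hh'$ on $\Omega'$ with $[d,\hh']\approx1-\ii\pp_D$. Set $\hh=\chi_1\mathsf k+\hh'T$ and $\pp=\pp_P+\pp_DT$. The first two identities follow from Step 3, and $\pp\ii=1$ by inspection of supports. Finally, replacing $\hh$ by $\hh(1-\ii\pp)$ arranges $\hh\ii=0$.
\end{proof}

\section{Gluing Analysis}\label{gluing}

This section proves Theorem \ref{maina}. We first reduce the flatness equation to $dW=0$. We then show that critical points produce sequences converging to $\nu$, and finally that every such sequence arises in this way.

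\subsection{Finite-Dimensional Reduction}
We use the following form of the inverse function theorem, which follows from Cauchy's estimates and the contraction principle. Suppose a holomorphic map of Banach spaces is tamely bounded on the unit ball, and its derivative at 0 has a tame inverse. Then on the ball of radius $e^{-\delta t}$ it is injective, with a tame Lipschitz constant for the inverse. It has a zero in that ball if its value at 0 is $\lesssim e^{-2\delta t}$.

Define
$$\CS(A_0(\zeta)+a)=\int_Y\tr\big(a\wedge F_0+\tfrac12a\wedge da+\tfrac13a\wedge a\wedge a\big).$$
The forms $\alpha_j$ and $F_0$ have disjoint supports. So for variations of both $\zeta$ and $a$ we have
\begin{equation}\label{variation}
d\CS(\dot A)=\int_Y\tr(\dot A\wedge F_A).
\end{equation}
Thus $\CS$ depends only on the connection, and it is invariant under the identity component of the gauge group.

\begin{prop}\label{kuranishi}
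For $\|y\|<e^{-2\delta t}$, the equations
\begin{equation}\label{extended}
F_{A_0(\zeta)+a}=\ii\kappa-\hh\psi,\qquad\hh a=0,\qquad\pp a=(0,y)
\end{equation}
have a unique solution $(a,\psi,\kappa)\in\Omega^1\oplus\Omega^3\oplus H^2$ of norm at most $e^{-\delta t}$. It is holomorphic in $(\zeta,y)$, and
\begin{equation}\label{size}
\|a-\ii y\|+\|\psi\|+|\kappa|\lesssim\|y\|^2+e^{-ct}.
\end{equation}
Put $A(\zeta,y)=A_0(\zeta)+a$ and $W=\CS(A(\zeta,y))$. A point of $U(\delta)$ is critical for $W$ if and only if $A(\zeta,y)$ is flat.
\end{prop}

\begin{proof}
On $\Omega^*\oplus H^*$, with $H^m$ placed in degree $m-1$, set $D(\omega,\kappa)=(d\omega-\ii\kappa,0)$ and $K(\omega,\kappa)=(\hh\omega,-\pp\omega)$. By Proposition \ref{homotopy}, $D^2\approx0$ and $DK+KD\approx1$. Also $K^4=0$ for degree reasons. Hence $(D+K)^2\approx1+K^2$ has a tame inverse, and so does $D+K$. Up to a sign, the restriction of $D+K$ to odd degrees is the linearization of \eqref{extended}. The triple $(\ii y,0,0)$ solves \eqref{extended} up to an error $\lesssim\|y\|^2+e^{-ct}$. This gives existence, uniqueness and \eqref{size}.

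If $A(\zeta,y)$ is flat, then $dW=0$ by \eqref{variation}. Conversely, suppose $dW=0$ at a point of $U(\delta)$, where $\|y\|<e^{-3\delta t}$. The Bianchi identity reads $(d+\mathrm{ad}\,a)(\ii\kappa-\hh\psi)=0$. Since $d\hh\approx1$ on $\Omega^3$ and $d\ii\approx0$, it gives $\|\psi\|\lesssim e^{-3\delta t}|\kappa|$. Cauchy's estimate applied to \eqref{size} gives $\|\partial_vA-\ii v\|\lesssim e^{-2\delta t}|v|$ for $v\in H^1$. So by \eqref{variation},
$$\Big|\int_Y\tr(\ii v\wedge\ii\kappa)\Big|\lesssim e^{-2\delta t}|v||\kappa|\qquad\text{for all }v\in H^1 .$$
The pairing is uniformly non-degenerate, so $\kappa=0$. Then $\psi=0$, and the curvature vanishes.
\end{proof}

We define $\Gl(\zeta,y)$ to be the holonomy of $A(\zeta,y)$. The next lemma moves any nearby connection into the family just constructed.

\begin{lm}\label{slice}
Let $B=A_0(\zeta)+b$ with $\|b\|\le e^{-5\delta t/2}$.
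\begin{enumerate}
\item[(i)] There is a unique pair $(\phi,\zeta')\in\Omega^0\times\C^k$ with $\|\phi\|+|\zeta'-\zeta|\le e^{-\delta t}$ such that $e^\phi\cdot B=A_0(\zeta')+b'$ satisfies $\hh b'=0$ and $\pp b'=(0,y')$ for some $y'$. It depends holomorphically on $B$.
\item[(ii)] If $b\approx\ii y$, then $(\zeta',y')\approx(\zeta,y)$.
\item[(iii)] We have $\|e^\phi\cdot B-A(\zeta',y')\|\lesssim\|F_B\|$ and $|W(\zeta',y')-\CS(B)|\lesssim\|F_B\|^2$. In particular, if $B$ is flat then $e^\phi\cdot B=A(\zeta',y')$.
\end{enumerate}
\end{lm}

\begin{proof}
Consider the map sending $(\phi,\zeta')$ to $\hh b'$ and the $\C^k$-component of $\pp b'$. At $b=0$ its derivative is the identity, up to signs and a negligible error, since $\hh d\approx1$ on $\Omega^0$, $\hh\ii=0$, $\pp d\approx0$ and $\pp\ii=1$. For small $b$ the derivative changes by $\lesssim\|b\|$. This proves (i). If $b\approx\ii y$, the value of the map at $(0,\zeta)$ is negligible, which proves (ii). The triple $(b',0,0)$ solves \eqref{extended} up to an error $\lesssim\|F_B\|$. This gives the first estimate in (iii), and the second follows from \eqref{variation}.
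\end{proof}

\subsection{Harmonic Maps and Frames}
We need the following compactness theorem; see \cite[Sec.~3]{KS}, \cite{DDW} and \cite{HWZ}.

\begin{thm}\label{KS}
Let $f_n:\widetilde Y\to\HH$ be equivariant harmonic maps of energy $O(t_n^2)$, where $t_n\to\infty$. Then $f_n$ is $O(t_n)$-Lipschitz. Along a subsequence, $\mathrm{dist}(f_n(x),f_n(x'))/2t_n$ converges locally uniformly to $\mathrm{dist}(F(x),F(x'))$ for an equivariant harmonic map $F$ to an $\R$-tree. Moreover, $(2t_n)^{-2}f_n^*g_{\HH}$ converges weakly to the directional energy tensor of $F$.
\end{thm}

It follows that \eqref{taubes} holds if and only if every such $F$ satisfies
\begin{equation}\label{localiso}
\mathrm{dist}(F(x),F(x'))=|u(x)-u(x')|\qquad\text{locally on }Y-S,\text{ where }\nu=du .
\end{equation}
Indeed, if the tensor of $F$ is $\nu\otimes\nu$, then locally $F$ is a unit speed curve composed with $u$. The distance from $F$ to any point is subharmonic, so it is a convex function of $u$. The curve is therefore injective, and hence a geodesic. The converse is immediate.

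From now on we consider sequences, usually suppress the index $n$, and pass to subsequences freely. A unimodular norm on a flat bundle defines an equivariant map to $\HH$. Two norms are within a factor $e^{o(t)}$ exactly when the two maps are within distance $o(t)$.

On a set where $\nu=du$, a {\bf $u$-frame} for a given norm is a flat unimodular frame $(v_+,v_-)$ such that
$$|a_+v_++a_-v_-|=e^{o(t)}\max\big(|a_+|e^{-tu},\,|a_-|e^{tu}\big)$$
uniformly. Such a frame exists exactly when the map to $\HH$ stays within $o(t)$ of a geodesic parameterized by $2tu$. A {\bf flow box} is a product of a disc and an interval on which $u$ is the interval coordinate.

\begin{lm}\label{frames}
\begin{enumerate}
\item[(i)] Suppose two $u$-frames are defined on a connected set containing $x$ and points where $u=u(x)\pm c_1$. Then their transition matrix is diagonal up to an error of norm $e^{-2c_1t+o(t)}$ at $x$.
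\item[(ii)] Suppose $\nu_\zeta\to\nu$, and $A_\ab(\zeta)+b$ is flat near a flow box, with $\sup|b|\to0$ in the plain norm. Then it has a $u$-frame for the plain norm, which differs from an $A_\ab(\zeta)$-parallel diagonal frame by $1+O(\sup|b|)$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) The transition matrix is constant and has norm $e^{o(t)}$ at the two given points. Each point bounds one off-diagonal entry.

(ii) Along a curve transverse to the leaves of $\nu_\zeta$, the slope of a flat line satisfies a Riccati equation. By \eqref{growth}, this equation keeps the slope relative to the growing eigenline $O(\sup|b|)$. So start $v_+$ in $L_+$ at the top of the curve, and $v_-$ in $L_-$ at the bottom. Then extend both along the leaves, where parallel transport by $A_\ab(\zeta)$ preserves the norm.
\end{proof}

\subsection{Critical Points Converge to $\nu$}

\begin{prop}\label{converge}
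Let $(\zeta_n,y_n)\in\Crit(W)\cap U(\eta_n)$ with $\eta_n\to0$. For large $n$, the representation $\rho_n=\Gl(\zeta_n,y_n)$ is irreducible, and its harmonic metric is within a factor $e^{o(t)}$ of the plain norm outside $O_2$. Moreover, $\rho_n$ converges to $\nu$.
\end{prop}

\begin{proof}
\underline{Step 1: An approximately harmonic map.} By \eqref{size}, $A(\zeta,y)=A_0(\zeta)+\ii y+O(e^{-7\delta t})$ in the shifted norm. On each box apply the gauge transformation $\exp(y_p\chi_1(\vartheta-H)n_+)$, where $H(x_3)$ is the Heaviside function. It is tame in the plain norm, and it removes $\ii y$ up to a negligible term. On each side of the plane $x_3=0$ the connection becomes $A_0(\zeta)+O(e^{-3\delta t})$ in the plain norm. The jump across the plane is $\exp(\pm y_p\chi_1n_+)$. This has norm $e^{o(t)}$, and it is exponentially close to 1 away from $p$.

Let $f^0:\widetilde Y\to\HH$ be the equivariant map defined by the plain norm in this gauge. It satisfies
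$$\mathrm{dist}(f^0(x),f^0(x'))\le Ct\,\mathrm{dist}(x,x')+o(t).$$
By Lemma \ref{frames}(ii), it has a $u$-frame near every point of $Y-S$.

Let $G_0$ be a local uniform limit, modulo constants, of functions $t^{-1}\mathrm{dist}(f^0,m_n)$ with $m_n\in\HH$, or of $t^{-1}$ times Busemann functions composed with $f^0$. We claim:
\begin{equation}\label{claim}
G_0\text{ is subharmonic, and it is not harmonic near any point of }\cZ .
\end{equation}
Near a point of $Y-S$, the function $G_0$ equals $\pm2u$ or $2|u-\mathrm{const}|$ up to a constant, so it is subharmonic there. It is Lipschitz and $S$ has capacity zero, so it is subharmonic across $S$ as well. If it were harmonic near a point of $\cZ$, then $dG_0=\pm2\nu$ would trivialize $\ell$ on a punctured neighborhood of that point. This is impossible, and \eqref{claim} follows.

\smallskip\noindent\underline{Step 2: Irreducibility.} If $\rho_n$ had an invariant line for infinitely many $n$, the corresponding Busemann functions would give a function $G_0$ on $\widetilde Y$ with invariant differential. Its Laplacian would be a non-negative measure on $Y$ of total mass zero. This contradicts \eqref{claim}.

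\smallskip\noindent\underline{Step 3: The harmonic map.} Let $f$ be the $\rho_n$-equivariant harmonic map. The generators of $\pi_1(Y)$ move $f^0(x)$ by $O(t)$, so $f$ has energy $O(t^2)$ and is $O(t)$-Lipschitz. The function $\Delta_n=\mathrm{dist}(f,f^0)$ descends to $Y$. Suppose that $\sup\Delta_n\ge c_1t$ along a subsequence, for some $c_1>0$. We may assume that $(\Delta_n-\sup\Delta_n)/t$ converges uniformly to a Lipschitz function $G$ with maximum 0.

Let $G(x_0)=0$, and let $m_n$ be the midpoint between $f(x_0)$ and $f^0(x_0)$. By hyperbolicity, on a fixed neighborhood of $x_0$,
$$\Delta_n=\mathrm{dist}(f,m_n)+\mathrm{dist}(f^0,m_n)+O(1).$$
The first term is subharmonic. So near $x_0$ we have $G=G_1+G_0$, with both terms subharmonic. By the maximum principle, $G\equiv0$ on $Y$. Taking $x_0\in\cZ$, we find that $G_0=-G_1$ is harmonic near $x_0$, contradicting \eqref{claim}.

Hence $\sup\Delta_n=o(t)$. This proves the statement about norms, and also \eqref{localiso}.
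\end{proof}

\subsection{Surjectivity of Gluing}

\begin{prop}\label{surjective}
Suppose $\rho_n$ converges to $\nu$. Then $\cT\ne\emptyset$ and, for large $n$, $\rho_n=\Gl(\zeta_n,y_n)$ with $(\zeta_n,y_n)\in\Crit(W)\cap U(\eta_n)$ and $\eta_n\to0$.
\end{prop}

\begin{proof}
Let $(V_n,\nabla)$ be the flat bundles. Until the last step, we measure with the harmonic metrics and let $t$ be the scale in \eqref{taubes}. Let $F$ be as in Theorem \ref{KS}.

\smallskip\noindent\underline{Step 1: Local frames.} A locally injective path in a tree is a geodesic. So \eqref{localiso} shows that $F$ is a geodesic composed with $u$ on every flow box. The same is true on each half $\{\pm x_3\geq0\}$ of a box, where the level sets of $u$ are connected. On a simply connected piece of a tube, $F$ embeds the tripod isometrically. Since triangles in $\HH$ are thin, $f_n$ is within $o(t)$ of the corresponding geodesic or ideal tripod, whose ends are found by prolonging the rays through the images of extreme points. In particular, every flow box has a $u$-frame.

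On a box, the two halves have $u$-frames with the same $v_+$, because we may use the same highest point for both. So the frames are $(v_+,v_-)$ and $(v_+,v_-+y_pv_+)$, and comparing norms at $p$ gives $|y_p|\le e^{o(t)}$. In the frame $(v_+,v_-+y_p\vartheta v_+)$, the connection form of $\nabla$ is $y_p\,d\vartheta\,n_+$. Use this frame to define $\sigma$ on the box.

On a tube, the three ends of the ideal tripod are spanned by flat vectors $e_j$ normalized as in Section \ref{models}. On $N_9$, the harmonic norm is within $e^{o(t)}$ of the model norm with weights $e^{\mp tu}$. The holonomy along the core is the product of the cyclic permutation and a matrix $M$, which has norm $e^{o(t)}$ throughout a cross-section of $N_9$. Apply \eqref{tripodnorm} at radius 9 on each wall. All three coordinates $\lambda_j$ of the trace-free part of $M$ are at most $e^{-54t+o(t)}$. So $M=\pm e^m$ with $m$ negligible on $N_8$. This identifies $V_n$ with $V_N$ on $N_8$, with connections differing by a negligible form. Use this identification to define $\sigma$ on the tube.

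\smallskip\noindent\underline{Step 2: A limiting configuration.} Cover the complement of $O_8$ by finitely many flow boxes disjoint from $O_7$, and take $u$-frames on slightly larger boxes. Each frame defines a local involution $\sigma$. By Lemma \ref{frames}(i), all the local involutions agree on overlaps up to negligible errors. Patch them by a partition of unity, and rescale so that $\sigma^2=1$. Then $\nabla\sigma$ is negligible outside $O_1$.

Cut off the negligible term on the tubes, so that the connection is exactly \eqref{wall} on $N_7$. Then take its $\sigma$-preserving part $\nabla'$. The curvature of $\nabla'$ is $F'\sigma$, where $F'$ is a closed, negligible, $\ell$-valued 2-form vanishing on $O_7$. On the double cover, $F'$ is the curvature of $L_+$, so its periods lie in $2\pi i\Z$. They therefore vanish for large $n$.

By Step 4 of Proposition \ref{homotopy} and the vanishing of $H^1(O_7-\cZ;\ell)$, the form $F'$ has a negligible primitive $\beta'$ vanishing on $O_6$. So $\nabla'-\beta'\sigma$ is a limiting configuration. It is therefore isomorphic to some $A_\ab(\zeta)$. The isomorphism is $\pm1$ on each tube of $O_6$, so it extends over $\cZ$. On each box of $O_6$ it is a constant diagonal matrix.

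\smallskip\noindent\underline{Step 3: Comparison of norms.} Outside $O_1$, the harmonic norms of the parallel sections of $L_\pm$ are locally $e^{\mp tu+o(t)}$, up to constant factors. Comparing holonomies along finitely many loops with \eqref{growth} gives $\Re\zeta=t[\nu]+o(t)$.

The logarithm of the ratio between the harmonic and plain norms on $L_\pm$ is therefore locally constant up to $o(t)$. It is $o(t)$ on $N_6-N_1$, and hence it is $o(t)$ everywhere outside $O_1$. In particular, the constant matrices on the boxes have norm $e^{o(t)}$, and we absorb them into the $y_p$.

We have shown that $\nabla\approx A_0(\zeta)+\ii y$ in the supremum norm, with $|y|\le e^{o(t)}$. Flatness gives the same statement in $\Omega^1$. Lemma \ref{slice} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maina}]
By Proposition \ref{converge}, $\Gl$ takes irreducible values on $\Crit(W)\cap U(\eta)$ when $\eta$ is small. We claim that it is also injective there when $\eta$ is small.

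If not, there are distinct critical points $(\zeta,y)$ and $(\zeta',y')$ in $U(\eta_n)$, with $\eta_n\to0$, whose connections are gauge equivalent. By Proposition \ref{converge}, both plain norms are within $e^{o(t)}$ of the same harmonic metric outside $O_2$, and $t'/t\to1$. Cover $Y-O_2$ by flow boxes. Lemma \ref{frames}(ii) gives two systems of $u$-frames, with errors $O(e^{-3\delta t})$. By Lemma \ref{frames}(i), the two systems differ by diagonal matrices up to negligible errors. So the transition functions of the two limiting configurations agree, after a diagonal change of frame, up to factors $1+O(e^{-3\delta t})$. The configurations therefore lie in the same component of $\cT$, and after a lattice translation $|\zeta-\zeta'|=O(e^{-3\delta t})$.

Both connections now have the form $A_0(\zeta)+O(e^{-3\delta t})$. Write the gauge transformation between them as $g_1+g_0$, with $g_1$ scalar and $g_0$ trace-free. Then
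$$\|dg_1\|+\|dg_0\|\lesssim e^{-3\delta t}(\|g_1\|+\|g_0\|),\qquad g_1^2=1-\det g_0 .$$
Since $\hh d\approx1$ on $\Omega^0$, these give $\|g_0\|\lesssim e^{-3\delta t}(1+\|g_0\|)$. So the gauge transformation is $\pm e^\phi$ with $\|\phi\|\lesssim e^{-3\delta t}$. Uniqueness in Lemma \ref{slice} forces $(\zeta,y)=(\zeta',y')$, a contradiction.

Characters near an irreducible one are represented by nearby flat connections. By Lemma \ref{slice}, these are gauge equivalent to $A(\zeta',y')$ for nearby $(\zeta',y')$. So $\Gl$ is open, which proves (i). Part (ii) follows from injectivity and Propositions \ref{converge} and \ref{surjective}.
\end{proof}

\section{The Leading Term and Applications}\label{applications}

\subsection{Extending the Walls}
The model connection cuts off each wall close to $\cZ$. To compute $W$, we continue the walls along the flow and evaluate $\CS$ on the improved connection.

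\begin{proof}[Proof of Theorem \ref{mainb}]
We allow $\delta$ to be small depending on $X$. Suppose first that $X$ is regular. A trajectory that leaves $O_1$ and returns to $S$ has length bounded below. So a sequence of separatrices ending on $S$, with lengths tending to $L_0$, subconverges to an unbroken one of length $L_0$. Those of length $L_0$ are isolated by transversality. Hence there are finitely many of them. There is also a $\lambda\in(0,L_0/4)$ such that no separatrix ending on $S$ has length in $(L_0,L_0+4\lambda]$. Put $L=L_0/2+\lambda$. If instead $L_0=\infty$, let $\lambda=1$ and let $L$ be arbitrarily large.

\smallskip\noindent\underline{Step 1: The improved connection.} Truncate all separatrices at length $L+\lambda<L_0$. They sweep out compact surfaces, which we call sheets, and they do not return to $S$. Lift each sheet to the double cover so that $\nu$ is positive along its separatrices. The lifts are embedded and disjoint away from their initial edges. In $Y$, two sheets meet only along links of length at most $2(L+\lambda)$, that is, along links of length $L_0$.

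On a thin neighborhood of each sheet, let $u$ be the primitive of $\nu$ that extends the length function. Let $\tilde\theta$ be a step function across the sheet, which near $\cZ$ depends only on $\arg z$. Let $n$ be the $A_\ab(\zeta)$-parallel extension of $n_j$ or of $y_pn_+$. Let $\chi_L(u)$ equal 1 for $u\le L$ and vanish for $u\geq L+\lambda$. Define
$$\beta=\sum_{\text{sheets}}\chi_L(u)\,d\tilde\theta\,n .$$
Apply to $A_\ab(\zeta)+\beta$ the tame gauge transformations $\exp(\chi_0(\tilde\theta-\theta_j)n_j)$ and $\exp(y_p\chi_1(\tilde\theta-\vartheta)n_+)$, which restore the original step functions near $S$. The result is a smooth connection $B$ on $V$, holomorphic in $(\zeta,y)\in U(\delta)$. Once a sheet has left $O_1$, its $n$ is negligible by \eqref{growth}, with an exponent independent of $L$. So $B\approx A_0(\zeta)+\ii y$.

The curvature $d_\ab\beta+\beta\wedge\beta$ is supported where $u\ge L$ on some sheet, or near a link. In the regular case, \eqref{growth} bounds the two terms by $Ce^{-2Lt+O(\delta t)}$ and $Ce^{-2L_0t+O(\delta t)}$. So
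$$\|F_B\|\le Ce^{-(L_0+2\lambda)t+O(\delta t)} .$$
If $L_0=\infty$, the second term vanishes. In that case the form in \eqref{growth} is at least $\frac12\nu$ along the flow, so $\|F_B\|\le C_Le^{-Lt/2}$ for large $L$.

\smallskip\noindent\underline{Step 2: The Chern--Simons invariant.} If the sheets are cut off close to $S$, then $\CS(B)=0$, because on each piece every term is a multiple of a single nilpotent. Now turn on the rest of $\beta$ linearly and integrate \eqref{variation}. The variation is supported away from $\cZ$, and the cubic term vanishes because $\beta$ is off-diagonal. We obtain
$$\CS(B)=\tfrac12\int_Y\tr(\beta\wedge d_\ab\beta).$$
Only pairs of sheets meeting along a link $\gamma$ contribute. Label the two sheets by 0 and 1. Their contribution is
$$\tr(n^0n^1)\int\chi_L(u^0)\,d\tilde\theta^0\wedge d\chi_L(u^1)\wedge d\tilde\theta^1 .$$
Near $\gamma$ we have $u^0+u^1=L_0<2L$, so $\chi_L(u^0)=1$ on the support of $d\chi_L(u^1)$. By transversality the integral is $\pm1$.

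The elements $n^0$ and $n^1$ lie in opposite root spaces, and $\tr(n^0n^1)$ is computed by parallel transport along $\gamma$. It equals a constant of modulus one times $y_\gamma e^{-2\langle\gamma,\zeta\rangle}$, where $\langle\gamma,\zeta\rangle=\sum\zeta_j\int_\gamma\alpha_j$ and $\gamma$ is lifted so that $\nu$ is positive along it. Since $w$ vanishes on $S$, we have $\int_\gamma\alpha_1=L_0$.

\smallskip\noindent\underline{Step 3: Conclusion.} Lemma \ref{slice} gives $(\zeta',y')\approx(\zeta,y)$, depending holomorphically on $(\zeta,y)$, with
$$|W(\zeta',y')-\CS(B)|\lesssim\|F_B\|^2 .$$
By the inverse function theorem, every point of $U(\delta/2)$ with large $t$ occurs as $(\zeta',y')$. Replacing $(\zeta,y)$ by $(\zeta',y')$ changes each monomial by a negligible multiple of $e^{-2L_0t}$. For $\delta\ll\lambda$, this proves (ii).

If $L_0=\infty$, then $\CS(B)=0$, so $W=O(e^{-Lt/2})$ on $U(\delta/2)$ for every $L$. As a function of $\zeta_1$ alone, $W$ is holomorphic on a half-plane and decays uniformly faster than every exponential. It vanishes by the Phragm\'en--Lindel\"of principle.
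\end{proof}

\subsection{Criteria for Gluing}

\begin{proof}[Proof of Corollary \ref{criteria}]
Part (a) is immediate from Theorems \ref{maina} and \ref{mainb}(i). For (b), differentiate the expansion in Theorem \ref{mainb}(ii), using Cauchy's estimate for the error. Differentiate in $\zeta_1$ if both ends of the link lie on $\cZ$, and in $y_p$ if one end is at $p$. On $U(\eta')$, the derivative of the leading term is at least a constant times $e^{-2L_0t-O(\eta't)}$ in modulus. For small $\eta'$ it dominates the error, so $W$ has no critical points in $U(\eta')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Suppose $W\not\equiv0$ over some component of $\cT$. Expand it there as a Fourier series $\sum_\mu w_\mu e^{-\mu\cdot\zeta}$ over the dual lattice. Since $P=\emptyset$, \eqref{size} shows that $W=O(e^{-ct})$ on $U(\eta)$. So $w_\mu\ne0$ implies
$$\mu_1\ge c+\eta\textstyle\sum_{j\ge2}|\mu_j| .$$
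Thus only finitely many such $\mu$ have $\mu_1=\mu\cdot[\nu]$ below any given bound. By hypothesis, the minimum of $\mu_1$ is attained at a single $\mu$. On $U(\eta')$ with $\eta'$ small, that term dominates the series for $\partial W/\partial\zeta_1$. So $W$ has no critical points in $U(\eta')$ over this component. The corollary now follows from Theorem \ref{maina}.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{examples}]
If $w_1(\ell)$ lifts to a class with coefficients in $\Z_4$, then $\cT\neq\emptyset$: send a generator of $\Z_4$ to an antidiagonal matrix in $\SL$. Such a lift exists in (a), because $\ell$ is pulled back from a punctured surface. It exists in (c), because $H_1(Y-\cZ;\Z_4)$ is freely generated by the meridians. In (a), take $X$ to be the gradient, for which $L_0=\infty$. In (c), $L_0=\infty$ would contradict Corollary \ref{criteria}(a).

For (b), take two copies of the planar trivalent graph consisting of two loops joined by an edge, with all edges of length one. Its three faces have perimeters 1, 1 and 4. Join corresponding faces of the two copies by flat cylinders. This gives a genus two surface with a quadratic differential having four simple zeros. Let $C$ be one of the cylinders of circumference 1, and make its height smaller than the other two. Each boundary circle of $C$ passes through a zero exactly once.

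Let $u$ be the height coordinate and $v\in\R/\Z$ the circular coordinate on $C$. Arrange that the two zeros have different values of $v$. On $C\times[0,1]$ use the metric
$$du^2+\big(dv+\tau(s)\,\varsigma(u)\,du\big)^2+ds^2 .$$
Here $\varsigma$ is a bump function of integral one, and $\tau$ increases from 0 to 1, is flat at the endpoints, and has $\tau'>0$ in between. Elsewhere use the product metric, after a conformal change on the surface that smooths the cone points. These metrics descend to the mapping torus of the Dehn twist along $C$.

The gradient of $u$ on $C\times[0,1]$ is $\partial_u-\tau\varsigma\,\partial_v$, which is divergence-free. So $\nu=\pm du$ is a Morse $\Z_2$-harmonic 1-form with $P=\emptyset$. It comes from the harmonic map to the tree dual to the three tori swept out by the core circles of the cylinders.

Take $X$ to be the gradient. As $s$ runs from 0 to 1, the separatrix from the lower zero of $C$ sweeps once around the upper boundary circle. So it hits the upper zero exactly once, and transversely. Every other separatrix ending on $\cZ$ is longer. By Corollary \ref{criteria}(b), $\nu$ is not a limit.
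\end{proof}

\end{document}
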